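\documentclass[11pt,letterpaper]{article}

\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[ruled,vlined,linesnumbered]{algorithm2e}
\usepackage{enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\Ex}{\mathbb{E}}
\newcommand{\cost}{\operatorname{cost}}
\newcommand{\rulename}[1]{\textnormal{\textsc{#1}}}

\title{Optimal Metric Distortion Is Inherently Sequential:\\ Deterministic Voting Needs Many Rounds or Many Bits}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In metric voting with $n$ voters and $m$ candidates, the best distortion of a deterministic rule is $3$.
\rulename{PluralityVeto} attains it with $O(n\log m)$ bits of communication, but its voters speak one at a time.
We prove that no deterministic protocol can attain it with both few rounds and few bits.
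Every deterministic $r$-round protocol with distortion $3$ communicates $\widetilde\Omega(n\min\{n,\sqrt m\}/r^2)$ bits.
For $m=n^2$, nearly linear communication therefore requires $\widetilde\Omega(\sqrt n)$ rounds, and $n^{o(1)}$ rounds require $n^{2-o(1)}$ bits, which is tight.
Randomness removes the obstacle: we give a protocol that always elects a candidate of distortion at most $3$, using polylogarithmically many rounds and nearly linear communication in expectation.

The lower bound comes from an adversary based on the spread lemma.
The same adversary determines, up to polylogarithmic factors, the deterministic tradeoff among rounds, communication, and approximation for bipartite matching on a blackboard.
This answers a question of Nisan.
\end{abstract}

\section{Introduction}

If voters send only short messages, must they take turns in order to elect a good candidate?
We consider this question for metric voting~\cite{ABEPS}.
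The $n$ voters and $m$ candidates are points of a hidden metric space, voters prefer closer candidates, and the cost of a candidate is the sum of its distances to the voters.
A rule sees only the rankings.
It has \emph{distortion} at most $\alpha$ if its winner never costs more than $\alpha$ times the optimum.

The optimal distortion of deterministic rules is $3$~\cite{ABEPS,GHS}.
\rulename{PluralityVeto}~\cite{KK} attains this value with $O(n\log m)$ bits in $\Theta(n)$ rounds.
Chen, Cheng, and Wang~\cite{CCW} asked how rounds and communication trade off.
For $r\ge2$, their protocol uses $r$ rounds and $\widetilde O(n\min\{n,m\}^{1/(r-1)})$ bits, but its distortion guarantee is $2r-1$.\footnote{The notation $\widetilde O$ and $\widetilde\Omega$ hides polylogarithmic factors.}
Their lower bound, which holds for any number of rounds, is $\Omega(n)$ bits for constant distortion.
This leaves open whether the three goals conflict at all:

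\begin{quote}
\em
Can a deterministic protocol achieve the optimal distortion with few rounds and nearly linear communication?
\end{quote}

Our main result shows that it cannot, whatever the messages and whatever the voting rule.

\begin{theorem}\label{thm:main}
Let $s$ be an integer with $2\le s\le\min\{n,\sqrt m\}$.
Every deterministic $r$-round voting protocol with distortion at most $3+1/s$ communicates
$\Omega\bigl(ns/(r^2\log^8 s)\bigr)$ bits in the worst case.
\end{theorem}

Take $m=n^2$.
Two rounds and $O(n^2\log n)$ bits suffice for distortion $3$: voters name their favorites and then rank all named candidates~\cite{CCW}.
By Theorem~\ref{thm:main}, allowing $n^{o(1)}$ rounds saves at most a factor $n^{o(1)}$, and reaching $\widetilde O(n)$ bits takes $\widetilde\Omega(\sqrt n)$ rounds.
If instead $n\ge m$, then $\operatorname{polylog}(m)$ bits per voter require $m^{1/4}/\operatorname{polylog}(m)$ rounds.

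The difficulty disappears if voters may toss coins, even when the guarantee must hold for every outcome of the coins.

\begin{theorem}\label{thm:random}
There is a randomized voting protocol whose winner always costs at most $3$ times the optimum, and which uses $O(\log^{10}n)$ rounds and $O(n\log m+n\log^{11}n)$ bits in expectation.
\end{theorem}

Our adversary also applies to the matching problem of Dobzinski, Nisan, and Oren~\cite{DNO}, in which each of $n$ players privately knows which of $n$ items they accept.
They gave a randomized $O(\log n)$-round protocol for approximate matching and asked about deterministic protocols.
Nisan~\cite[Open Problem~3]{Nisan} asked whether a deterministic protocol can find a perfect matching with few rounds of short messages.

\begin{theorem}\label{thm:matching}
If a deterministic protocol finds an $\alpha$-approximate maximum matching with $r$ rounds and $B$ bits, then
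$B+n=\Omega\bigl(n^2/(\alpha r\log^5n)\bigr)$.
The bound with $\alpha=1$ also holds for finding a perfect matching when one exists.
\end{theorem}

For approximate matching, this is tight up to polylogarithmic factors: the demand-query algorithm of Mehra, Mukhopadhyay, and Shah~\cite{MMS} gives a protocol with $\widetilde O(n+n^2/(\alpha r))$ bits for an $O(\alpha)$-approximation.

In our hard elections, voters demote sparse sets of special candidates, called items, to the bottom of their rankings.
A protocol with distortion $3$ must, in effect, either find a rarely demoted item or verify that every item is demoted by someone.
The adversary keeps a large family of possible sets for each voter.
In each round, it uses the spread lemma to answer as if all these sets lay inside one small random set, so the protocol finds demotions for only a few items.
When an item starts to look rarely demoted, the adversary switches to sampling that item independently for each voter.
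An entropy argument shows that few items need this treatment.

Two gaps remain for voting.
When $m<n^2$, our lower bound does not match the two-round upper bound.
When $m=n^2$ and $r$ is polynomial in $n$, it is a factor $\widetilde O(r)$ below the $\widetilde O(n^2/r)$ bits needed to run \rulename{PluralityVeto} in batches of about $n/r$ voters.

\subsection{Related Work}

\paragraph{Metric distortion.}
Anshelevich et al.~\cite{ABEPS} proved the lower bound of $3$, and Gkatzelis, Halpern, and Shah~\cite{GHS} matched it using perfect matchings.
Kizilkaya and Kempe~\cite{KK} found the veto process that Theorem~\ref{thm:random} parallelizes in a relaxed form.
Our hard metrics are the biased metrics of Charikar and Ramakrishnan~\cite{CR}.
Randomized rules can have \emph{expected} distortion below $3$~\cite{CRWW,Cai}, which is a different guarantee from that of Theorem~\ref{thm:random}.

\paragraph{Communication and rounds.}
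Kempe~\cite{Kempe} proved distortion lower bounds for one-round mechanisms in which all voters use the same encoding.
Other lower bounds restrict the form of the messages, for example to truncated rankings or pairwise comparisons~\cite{AFP,EHM}.
The closest work is~\cite{CCW}, whose model we use.

\paragraph{Matching with limited interaction.}
Following~\cite{DNO,ANRW}, Braverman and Oshman~\cite{BO} proved that matching with polylogarithmic messages needs $\Omega(\log n/\log\log n)$ rounds, even with randomness.
Polynomial round lower bounds were known for deterministic \emph{demand queries}~\cite{Nisan,MMS}.
Nisan's query adversary combines a random hitting set with special treatment of heavily queried vertices.
Our adversary follows that outline while allowing arbitrary messages.

\paragraph{Techniques.}
The spread lemma is due to Alweiss et al.~\cite{ALWZ} and was sharpened by Frankston et al.~\cite{FKNP}.
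Our coupling version follows from the resampling proof of Mossel et al.~\cite{MNSZ}.
Restoring the density of a family after each message is standard in lifting theorems~\cite{GPW}, where sunflowers have also been used~\cite{LMMPZ}.
The randomized protocol uses the random proposals of~\cite{DNO} and adapts the parallel trimming method of Chen et al.~\cite{CMPS}.

\section{Preliminaries}

Each voter $v$ has a strict ranking $\succ_v$ of the candidate set $C$, and $\succeq_v$ also allows equality.
A metric $d$ is consistent with the rankings if $d(v,a)\le d(v,b)$ whenever $a\succ_v b$.
Let $\cost(a)=\sum_v d(v,a)$.
The distortion of a protocol is the supremum of $\cost(w)/\min_o\cost(o)$ over all profiles and consistent metrics, where $w$ is its winner.

\paragraph{Communication model.}
In each round, all voters simultaneously post binary strings on a blackboard.
A message may depend on the sender's identity, their input, and the earlier rounds.
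Empty messages are allowed and cost nothing.
The output is a function of the transcript, and the communication is the total length of all messages.
We use one bound from~\cite[Lemma~A.1]{CCW}: for $m\ge2$, a deterministic protocol with distortion at most $\alpha\ge3$ needs at least $2n/(\alpha+1)$ bits.

\paragraph{Bounding distortion.}
For upper bounds, we use the following result of~\cite{GHS}.
If there is a permutation $\phi$ of the voters such that every $v$ weakly prefers $w$ to the favorite of $\phi(v)$, then $\cost(w)\le3\cost(o)$ for every candidate $o$ and every consistent metric.
For lower bounds, we use a construction of~\cite{CR}.

\begin{lemma}\label{lem:metric}
Let $x:C\to\mathbb R_{\ge0}$ satisfy $x(o)=0$ for some $o\in C$.
Let $c_v\ge0$, not all zero, satisfy $x(a)-x(b)\le c_v$ whenever $a\succ_v b$.
Put $y_v(a)=\min\{x(b):a\succeq_v b\}$.
A protocol that elects $w$ on this profile has distortion at least
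\[
3+\frac{2\sum_v\bigl(y_v(w)-c_v\bigr)}{\sum_v c_v}.
\]
\end{lemma}

\begin{proof}
For $\eta>0$, set $d(v,a)=\eta+c_v+2y_v(a)$.
These distances are consistent with the rankings.
For voters $u,v$, we have $y_v(a)\le x(a)\le y_u(a)+c_u$.
Hence $d(v,a)\le d(v,b)+d(u,b)+d(u,a)$ for all candidates $a,b$, so the shortest-path metric of the complete voter--candidate graph extends $d$.
Now use $y_v(o)=0$ and let $\eta\to0$ in $\cost(w)/\cost(o)$.
\end{proof}

\paragraph{Spread distributions.}
Fix a finite set $E$, an integer $\ell\ge2$, and probabilities $0<p_e\le1/(12\ell)$ for $e\in E$.
Write $p(K)=\prod_{e\in K}p_e$.
A random set $X\subseteq E$ is \emph{spread} if $\Pr[K\subseteq X]\le3^{|K|}p(K)$ for all $K\subseteq E$.
A \emph{random cover} is a set that contains each $e$ independently with probability $12\ell p_e$.
The next lemma is proved in Appendix~\ref{apx:coupling}.

\begin{lemma}\label{lem:coupling}
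Every spread random set $X$ can be coupled with a random cover $W$ so that $\Pr[X\not\subseteq W]\le|E|2^{-\ell}$.
\end{lemma}

\section{The Adversary}\label{sec:adversary}

Consider a deterministic protocol with $r$ rounds and at most $B$ bits, in which each of $N$ players holds a subset of $E$.
The set $E$ is the disjoint union of a set $A$ of \emph{items} and a set $Z$ of \emph{decoys}.
Let $p_e=p$ for items and $p_e=q$ for decoys, where $p,q\le1/(12\ell)$.
Define
\[
L=10^4\ell^2,\qquad \delta=|E|2^{-\ell},\qquad \Phi=N+B\ln(4r+4),
\]
and assume that
\begin{equation}\label{eq:assume}
Np\ge L\qquad\text{and}\qquad\delta\le p/4.
\end{equation}
Let $\pi$ be the product measure on subsets of $E$ with marginals $p_e$.

The \emph{state} of player $v$ consists of a nonempty family $F_v\subseteq2^E$ and a set $R_v\subseteq E$ of \emph{fixed} elements, on which all members of $F_v$ agree.
The other elements are \emph{free}.
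Let $Q_v\supseteq F_v$ be the family of all sets that agree with the members of $F_v$ on $R_v$, and define
\[
\mu_v=\pi(\,\cdot\mid F_v),\qquad D_v=\ln\frac{\pi(Q_v)}{\pi(F_v)}\ge0.
\]
We call $D_v$ the \emph{deficiency} of $v$.
An item $w$ is \emph{strong} for $v$ if $\mu_v(w\in X)\ge p/2$, and \emph{weak} otherwise.

The adversary is the random process in Algorithm~\ref{alg:adversary}.
It divides the players into $L$ batches of size at most $\beta=\lceil N/L\rceil$.
Handling one batch in one round is a \emph{step}, and each player in that batch takes a \emph{turn}.
The set $T$ records the items that have been weak for many players.

\begin{algorithm}[ht]
\caption{The adversary}\label{alg:adversary}
$T\gets\emptyset$, and $F_v\gets2^E$, $R_v\gets\emptyset$ for every player $v$\;
\For{each round $t=1,\ldots,r$ and each batch in order}{
  Add to $T$ every item that is weak for at least $N/2$ players\label{line:critical}\;
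  Draw a shared random cover $W$\;
  \ForEach{player $v$ in the batch, independently}{
    Draw a private random cover $W'_v$\;
    Let $W_v$ agree with $W$ on $A\setminus T$ and with $W'_v$ on $T\cup Z$\;
    Draw $X_v\in F_v$ from its conditional law given $W_v$, under the coupling of Lemma~\ref{lem:coupling} for the free part of $\mu_v$\label{line:sample}\;
    \emph{Reveal:} keep in $F_v$ only the sets that agree with $X_v$ on $T$, and add $T$ to $R_v$\;
    \emph{Speak:} post the round-$t$ message of input $X_v$, and keep in $F_v$ only the sets that send this message\;
    \While{some set $K$ of free elements has $\mu_v(K\subseteq X)>3^{|K|}p(K)$}{
      \emph{Test} the first such $K$ in a fixed order: if $K\subseteq X_v$, keep only the sets containing $K$ and add $K$ to $R_v$; otherwise, keep only the sets not containing $K$\;
    }
  }
}
\end{algorithm}

Every test fixes a new element or shrinks $F_v$, so the loop ends.
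Thus, at the start of every turn, the free part $X\setminus R_v$ of $X\sim\mu_v$ is spread, and line~\ref{line:sample} is well defined.
Conditioned on all earlier steps, $W_v$ is a random cover, so $X_v$ has law $\mu_v$.
The samples of different players are correlated through $W$.

A player's latest sample always belongs to their family.
At the end, \emph{every input in $\prod_vF_v$ produces the transcript that the adversary posted}.
In particular, this transcript has at most $B$ bits, and the protocol has the same output on all these inputs.

\section{Analysis of the Adversary}

We show that the final families are large (Lemma~\ref{lem:budget}), that they contain an input using few items (Lemma~\ref{lem:concentrated}), and that every item is nevertheless strong for many players (Lemma~\ref{lem:strong}).
The first two lemmas also hold, with the same proofs, if line~\ref{line:critical} is omitted so that $T$ stays empty.

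\subsection{Deficiency}

\begin{lemma}\label{lem:budget}
At the end, $\Ex\sum_vD_v\le\Phi$ and $\Ex|T|\le16\Phi/(Np)$.
\end{lemma}

\begin{proof}
Each operation partitions $F_v$ and keeps the part containing $X_v$.
Given the earlier steps and the earlier outcomes in the same turn, $X_v$ has the current law $\mu_v$.
We bound the expected change in $D_v$ for each operation.

Consider a test of $K$, which is necessarily nonempty, and let $a=\mu_v(K\subseteq X)$.
If $K\subseteq X_v$, the change is $\ln(p(K)/a)<-|K|\ln3<-1$.
Otherwise, it is $\ln(1/(1-a))$.
The expected change is at most $-a+(1-a)\ln(1/(1-a))\le0$.

When $v$ speaks, the expected change is the entropy of the message $M$.
This is at most $\Ex\ln(1/\gamma(M))$ for any distribution $\gamma$ on binary strings.
Give the empty string mass $r/(r+1)$ and each other string $M$ mass $4^{-|M|}/(r+1)$.
Then $\ln(1/\gamma(M))\le1/r+|M|\ln(4r+4)$, so all $rN$ messages together contribute at most $\Phi$.

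For a reveal, the expected change is minus the Kullback--Leibler divergence between the marginals of $\mu_v$ and $\pi$ on $T\setminus R_v$.
Divergence from a product measure is at least the sum of the divergences of the coordinates.
A coordinate with marginal $a<p/2$ contributes at least $(p-a)^2/(2p)\ge p/8$.
Therefore, if $I_1$ counts the pairs $(v,w)$ for which $w$ is free and weak when $v$ reveals it, then
\[
\Ex\sum_vD_v\le\Phi-\frac p8\,\Ex I_1.
\]
This proves the first claim.
Since $D_v$ is the divergence of $\mu_v$ from the product measure $\pi(\,\cdot\mid Q_v)$, we also have $\sum_vD_v\ge pI_2/8$, where $I_2$ counts the pairs $(v,w)$ with $w$ free and weak for $v$ at the end.
Hence $\Ex[I_1+I_2]\le8\Phi/p$.

Only a reveal can fix an element to be absent.
So when an item $w$ enters $T$, it is free and weak for at least $N/2$ players.
The state of such a player $v$ does not change before their next turn.
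The pair $(v,w)$ is counted in $I_1$ if that turn exists, and in $I_2$ otherwise.
Thus $|T|N/2\le I_1+I_2$, which proves the second claim.
\end{proof}

\subsection{An Input That Uses Few Items}

Call $v$ \emph{lost} if $X_v\setminus R_v\not\subseteq W_v$ at some execution of line~\ref{line:sample}.
Let $X_v^*\in F_v$ be the last sample of $v$.

\begin{lemma}\label{lem:concentrated}
With probability at least $0.8-\delta$, all of the following hold.
\begin{enumerate}[label=(\alph*),nosep]
\item At most $10\delta rN$ players are lost.
\item There is a set $H$ of at most $120\ell rLp|A|$ items such that $X_v^*\cap A\subseteq H\cup T$ for every player $v$ who is not lost.
\item Each decoy lies in $X_v^*$ for at most $72\ell qrN+\ell$ players $v$ who are not lost.
\end{enumerate}
\end{lemma}

\begin{proof}
Each of the $rN$ couplings fails with probability at most $\delta$.
By Markov's inequality, (a) fails with probability at most $0.1$.

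A new sample agrees with the previous one on the fixed elements.
By induction, if $v$ is not lost, then $X_v^*$ lies in the union of the sets $W_v$ over all turns of $v$.
Let $H$ be the set of items in the $rL$ shared covers.
Its expected size is at most $12\ell rLp|A|$, so (b) fails with probability at most $0.1$.

The number of private covers containing a given decoy is binomial with mean $12\ell qrN$.
A binomial variable reaches a value $t$ that is at least six times its mean with probability at most $2^{-t}$.
Hence (c) fails with probability at most $|Z|2^{-\ell}\le\delta$.
\end{proof}

\subsection{Every Item Stays Strong for Many Players}

\begin{lemma}\label{lem:strong}
With probability at least $1-\delta$, every item is strong for at least $Np/256$ players at the end.
\end{lemma}

\begin{proof}
Fix an item $w$.
It is initially strong for everyone, and one step changes at most $\beta\le2N/L\le N/4$ states.
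If $w$ never enters $T$, it is therefore strong for at least $N/4$ players at the end.
Otherwise, it is strong for at least $N/4$ players when it enters $T$.
Condition on the history up to that moment.

Among these players, $w$ stays strong for those who have already fixed it or who have no further turn.
If there are at least $N/8$ of them, we are done.
Otherwise, there is a set $Y$ of at least $N/8$ players for whom $w$ is free and strong at the start of their next turn.
Let $\xi_v$ indicate that $w\in X_v\cap W_v$ at that turn.
If $\xi_v=1$, the reveal fixes $w$ to be present, and $w$ stays strong for $v$.

Consider a step in which the players in $Y'\subseteq Y$ take that turn, and condition on the earlier steps.
Given the shared cover $W$, the variables $\xi_v$ for $v\in Y'$ are independent.
Let $a_v=\Pr[\xi_v=1\mid W]$.
Since $w\in T$, its membership in $W_v$ is decided by the private cover, so $a_v\le12\ell p$.
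Lemma~\ref{lem:coupling} gives $\Ex a_v\ge p/2-\delta\ge p/4$.

Put $\theta=1/(12\ell p\beta)$.
Then $\theta\le1$ by~\eqref{eq:assume}, and $\theta\sum_{Y'}a_v\le1$.
Using $e^{-z}\le1-z/2$ for $z\in[0,1]$ twice,
\[
\Ex\, e^{-\theta\sum_{Y'}\xi_v}
\le\Ex\, e^{-\theta\sum_{Y'}a_v/2}
\le1-\frac\theta4\sum_{Y'}\Ex a_v
\le e^{-\theta p|Y'|/16}.
\]
Applying this to the steps in succession gives $\Ex e^{-\theta\sum_Y\xi_v}\le e^{-\theta Np/128}$.
Since $\theta Np\ge L/(24\ell)$, Markov's inequality yields
\[
\Pr\Bigl[\sum_Y\xi_v\le Np/256\Bigr]\le e^{-\theta Np/256}\le e^{-L/(6144\ell)}\le2^{-\ell}.
\]
A union bound over the items completes the proof.
\end{proof}

\section{The Lower Bounds}

\subsection{Metric Distortion}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\ell=\lceil5\log_2s\rceil$, and let $C_0$ be a sufficiently large absolute constant.
If $s<C_0r^2\ell^7$, the theorem follows from the $\Omega(n)$ bound of~\cite{CCW}.
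So assume $s\ge C_0r^2\ell^7$.
With $L=10^4\ell^2$, set
\[
p=\frac1{480\ell rL},\quad q=\frac1{72rs},\quad u=\Bigl\lceil\frac ns\Bigr\rceil,\quad f=4\ell u,\quad g=\frac{np}{10^4},\quad k=\Bigl\lfloor\frac gf\Bigr\rfloor,\quad N=n-kf.
\]
Then $k=\Theta(s/(r\ell^4))$, $1\le k\le s$, and $N\ge n/2$.
Designate $k$ candidates as items and $\lfloor s^2/2\rfloor$ as decoys.
The remaining candidates, of which there are at least $s$, are \emph{fillers}.
Our assumption on $s$ gives $q\le1/(12\ell)$, $Np\ge L$, and $\delta\le s^{-3}\le\min\{p/4,\,1/(10rs)\}$.
In particular,~\eqref{eq:assume} holds.

\medskip\noindent\emph{The elections.}
Each item has $f$ \emph{supporters}, with a fixed ranking that lists this item first, then the other items, and then all other candidates.
The other $N$ voters are the players.
Assign each player $v$ a filler $t_v$, using each filler at most $u$ times.
A player with input $X\subseteq A\cup Z$ has the ranking
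\[
t_v\ \succ\ X\cap Z\ \succ\ A\setminus X\ \succ\ (\text{all other fillers and decoys})\ \succ\ X\cap A,
\]
with a fixed order inside each block.

On these elections, a $B$-bit voting protocol is a protocol of the kind considered in Section~\ref{sec:adversary}, because the supporters' messages are determined by the transcript.
By Markov's inequality and $0.4+2\delta<1$, the adversary has an outcome in which the conclusions of Lemmas~\ref{lem:concentrated} and~\ref{lem:strong} hold, $\sum_vD_v\le10\Phi$, and $|T|\le160\Phi/(Np)$.
Fix this outcome, and let $w$ be the winner on $\prod_vF_v$.

Suppose that $\Phi\le c_0ns/(r^2\ell^7)$ for a sufficiently small absolute constant $c_0$.
Since $Npk=\Theta(ns/(r^2\ell^7))$ and $gq|Z|=\Theta(ns/(r^2\ell^3))$, we obtain
\begin{equation}\label{eq:small}
|T|\le k/4\qquad\text{and}\qquad\frac{11\Phi}{q|Z|}\le g.
\end{equation}
We show that the distortion exceeds $3+1/s$.

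\medskip\noindent\emph{Case 1: $w$ is not an item.}
Give each player the input $X_v^*$.
We have $|H|\le k/4$, so some item $j$ lies outside $H\cup T$.
A voter who prefers $w$ to $j$ must be a player who is lost, has $t_v=w$, or has $w\in X_v^*\cap Z$.
At most $u$ players are lost, and at most $u$ share a filler.
By Lemma~\ref{lem:concentrated}(c), at most $\ell N/s+\ell\le2\ell u$ players who are not lost share a decoy.
Hence at most $3\ell u$ voters prefer $w$ to $j$.

Apply Lemma~\ref{lem:metric} with $x(j)=0$ and $x=1$ elsewhere.
Take $c_v=0$ for the supporters of $j$ and $c_v=1$ for everyone else.
Then $\sum_v(y_v(w)-c_v)\ge f-3\ell u\ge n/s$ and $\sum_vc_v\le n$.
The distortion is at least $3+2/s$.

\medskip\noindent\emph{Case 2: $w$ is an item.}
If $w$ is strong for $v$, let $G_v$ consist of the members of $F_v$ that contain $w$.
Otherwise, let $G_v=F_v$.
Say that $v$ \emph{excludes} a decoy if no member of $G_v$ contains it, and let $z_v$ be the number of decoys that $v$ excludes.
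These decoys are free, because a decoy is never fixed to be absent.
If $w$ is strong and free for $v$, then
\[
\frac p2\,e^{-D_v}\pi(Q_v)\le\pi(G_v)\le p(1-q)^{z_v}\pi(Q_v).
\]
In all other cases, $G_v=F_v$ and $e^{-D_v}\le(1-q)^{z_v}$.
Thus $qz_v\le D_v+1$ for every player, and $\sum_vz_v\le11\Phi/q$.
By~\eqref{eq:small}, some decoy $o$ is excluded by at most $g$ players.

Give each player an input from $G_v$, containing $o$ whenever possible.
Call a voter \emph{good} if they are a player whose input contains $o$.
At most $g+kf\le2g$ voters are not good.
By Lemma~\ref{lem:strong}, at least $Np/256\ge19g$ inputs contain $w$, so at least $18g$ good voters have $w$ in their input.

Apply Lemma~\ref{lem:metric} with $x(o)=0$, $x=2$ on the items, and $x=1$ elsewhere.
A good voter ranks $o$ above every item, so we may take $c_v=1$.
For the other voters, take $c_v=2$.
Every good voter has $y_v(w)\ge1$.
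If their input contains $w$, then only items are ranked below $w$, and $y_v(w)=2$.
Therefore
\[
\sum_v\bigl(y_v(w)-c_v\bigr)\ge18g-2\cdot2g=14g\ge14f\ge14n/s.
\]
Since $\sum_vc_v\le2n$, the distortion is at least $3+14/s$.

\medskip
Both cases contradict the guarantee of the protocol, so $\Phi>c_0ns/(r^2\ell^7)$.
For $C_0\ge2/c_0$, this implies $\Phi\ge2N$, and hence $B\ln(4r+4)\ge\Phi/2$.
The theorem follows because $r\le s$.
\end{proof}

\subsection{Bipartite Matching}

\begin{proof}[Proof of Theorem~\ref{thm:matching}]
Let $\nu$ be the size of a maximum matching.
We prove the bound for protocols whose transcript distinguishes $\nu\ge n/2$ from $\nu<n/(2\alpha)$.
An $\alpha$-approximate matching does this.
So does a protocol for perfect matching, with $\alpha=1$, after we add $\lfloor n/2\rfloor$ items that everyone accepts and $\lfloor n/2\rfloor$ players who accept everything.
If a protocol may output unacceptable pairs, one more round of $O(n)$ bits identifies them.

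Let $N=|A|=n$, $Z=\emptyset$, $\ell=\lceil5\log_2n\rceil$, and $p=1/(480\alpha\ell rL)$.
We may assume $n\ge C_0\alpha r\ell^5$ for a large constant $C_0$, since the bound is otherwise trivial.
Then~\eqref{eq:assume} holds and $10\delta rn<1$.
Run the adversary without line~\ref{line:critical}.
By Lemmas~\ref{lem:budget} and~\ref{lem:concentrated}, some outcome has $\sum_vD_v\le10\Phi$, no lost player, and $|H|\le n/(4\alpha)$.
The input $(X_v^*)_v$ then has $\nu\le n/(4\alpha)$.

No item is fixed to be absent, so at most $D_v/p$ items lie in no member of $F_v$.
At least $n/2$ players have $D_v\le20\Phi/n$.
If $\Phi\le n^2p/40$, each of them has at least $n/2$ items that occur in their family.
Choosing distinct items greedily gives an input in $\prod_vF_v$ with $\nu\ge n/2$, a contradiction.
Hence $\Phi>n^2p/40$, and $\Phi=O((B+n)\log n)$ gives the bound.
\end{proof}

\section{A Randomized Protocol with Few Rounds}

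In the first round, voters name their favorites.
This creates $n$ \emph{tokens}, one copy of each voter's favorite.
Voters rank tokens as they rank the underlying candidates, and break ties in a fixed order.
The protocol keeps a set $U$ of voters and a set $Y$ of tokens, initially all of them, with $|U|=|Y|\ge1$.
A \emph{veto} removes one voter and one token.
We maintain the following invariant:
\begin{equation}\label{eq:invariant}
\text{every removed voter ranks the token they vetoed below all tokens in $Y$.}
\end{equation}
When one token remains, its candidate $w$ wins, and we pair this token with the last voter.
Every voter then weakly prefers $w$ to the candidate of their paired token, so $w$ has distortion at most $3$ by~\cite{GHS}.
It remains to carry out many vetoes at once.
All later messages have $O(\log n)$ bits.

\subsection{Splitting the Voters}

\begin{lemma}\label{lem:maximal}
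Suppose that at most $n$ voters each know their neighbors in a public set of $\operatorname{poly}(n)$ requests.
They can find a maximal matching in $O(\log n)$ expected rounds.
\end{lemma}

\begin{proof}
In each round, every unmatched voter proposes to a uniformly random unmatched neighbor, if there is one.
Each request accepts its proposer of smallest identifier.
Fix a voter $v$ who proposes, and condition on the proposals of voters with smaller identifiers.
If these cover at least half of the unmatched neighbors of $v$, then the number of such neighbors halves.
Otherwise, $v$ is matched with probability at least $1/2$.
After $O(\log n)$ events of these two kinds, $v$ stops proposing.
A Chernoff bound and a union bound finish the proof.
\end{proof}

\begin{lemma}\label{lem:split}
Suppose that each $v\in U$ privately holds a set $P_v\subseteq Y$.
In $O(\log^5n)$ expected rounds, the voters can find a set $S\subseteq Y$ and \emph{place} some of the voters, each $v$ at a token of $P_v$, so that:
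\begin{enumerate}[label=(\alph*),nosep]
\item $O(\log^2n)$ voters are placed at any one token;
\item every unplaced voter $v$ has $P_v\subseteq S$;
\item every $x\in S$ is assigned two unplaced voters $v$ with $x\in P_v$, and no voter is assigned twice.
\end{enumerate}
\end{lemma}

\begin{proof}
The \emph{neighbors} of a token $x$ are the unplaced voters $v$ with $x\in P_v$.
Tokens of $S$ will \emph{hold} disjoint sets of neighbors.
Initially, $S=Y$ and no voter is placed or held.
Choose an integer $b_0=O(\log n)$ with $(b_0+1)n\le2^{b_0-1}$, and run stages $b=b_0,b_0-1,\ldots,2$.
At the start of stage $b$, we ensure that (b) holds, that each $x\in S$ holds $h(x)\le b+1$ voters, and that
\begin{equation}\label{eq:shortfall}
\sum_{x\in S}\bigl(b+1-h(x)\bigr)\le\Delta:=2^{b-1}.
\end{equation}

The stage gives each unplaced voter price $0$ and then performs \emph{sweeps}.
At the start of a sweep, each $x\in S$ issues $\max\{0,b-h(x)\}$ requests, which are adjacent to its neighbors.
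For $i=0,\ldots,4b-1$ in turn, we find a maximal matching between the unserved requests and the unplaced voters of price $i$.
Each matched voter serves the request and \emph{moves} to its token, possibly the token that already holds them, and their price becomes $i+1$.
We stop after the first sweep with fewer than $\Delta/4$ moves.

Sweeps never decrease the number of held voters, so by~\eqref{eq:shortfall}, at most $\Delta$ tokens of $S$ hold $b$ or fewer voters.
A token that has issued a request holds at most $b$ voters for the rest of the stage, and every voter of positive price is held by such a token.
Thus at most $b\Delta$ voters have positive price.
There are at most $4b^2\Delta$ moves, and hence at most $16b^2+1$ sweeps.

If a request of $x$ is unserved after the matchings for prices $0,\ldots,i-1$, then maximality shows, by induction on $i$, that all neighbors of $x$ have price at least $i$.
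Consequently, if $x$ holds a voter of price $i+1$, all its neighbors have price at least $i$.
If $x$ has an unserved request after a sweep, all its neighbors have price $4b$.

To end the stage, choose $j\in\{1,\ldots,4b\}$ such that at most $\Delta/4$ voters have price exactly $j$.
Delete from $S$ every token that holds a voter of price greater than $j$ or has an unserved request from the last sweep.
Then place each voter of price at least $j$ at the token holding them.
All neighbors of the deleted tokens become placed, so (b) is preserved.
Finally, each token that still holds $b+1$ voters releases one.

The remaining tokens had all their last requests served.
Their total shortfall below $b$ is therefore at most the number of moves in the last sweep plus the number of voters of price $j$.
This is less than $\Delta/2$, which gives~\eqref{eq:shortfall} for the next stage.
After stage $2$, the shortfall is less than $1$, which gives (c).
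Each stage places at most $b_0$ voters at a token, which gives (a).
In total, we apply Lemma~\ref{lem:maximal} at most $O(b_0^4)$ times.
\end{proof}

\subsection{Round and Communication Complexity}

\begin{proof}[Proof of Theorem~\ref{thm:random}]
The protocol runs in phases.
At the start of a phase, assign the voters in $U$ distinct \emph{targets} in $Y$.
A voter is \emph{live} if they are in $U$ and their target is in $Y$.
For a live voter $v$, let $a_v$ be the number of tokens of $Y$ that they rank below their target.

Repeat the following $\lfloor\log_2n\rfloor+1$ times.
For each live $v$, let $P_v$ consist of their $\lceil a_v/2\rceil$ worst tokens in $Y$.
For the other voters, let $P_v=\emptyset$.
Apply Lemma~\ref{lem:split}.
Each placed voter takes the token where they were placed as their new target, and each token of $S$ is vetoed by one of its two assigned voters.
For a vetoing voter $v$, the set $P_v\subseteq S$ is a bottom segment of their ranking of $Y$, so~\eqref{eq:invariant} is preserved.
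Also $|S|\le|U|/2$, so $Y$ stays nonempty.

Each repetition at least halves $a_v$ for every voter who stays live.
Indeed, a placed voter has a new target in $P_v$, and for an unplaced voter all of $P_v$ has been removed.
After the repetitions, each live voter's target is therefore their worst token in $Y$.
End the phase by letting one such voter veto each of these targets, stopping if only one token remains.
These vetoes preserve~\eqref{eq:invariant} and need no communication.

Unless only one token remains, nobody is now live.
Every voter present at the start of the phase has either vetoed or lost their target.
By Lemma~\ref{lem:split}(a), a token is the target of $O(\log^3n)$ voters during the phase.
Hence the phase removes an $\Omega(1/\log^3n)$ fraction of the tokens, and there are $O(\log^4n)$ phases.
Each takes $O(\log^6n)$ expected rounds.
The first round uses $O(n\log m)$ bits and every later round uses $O(n\log n)$ bits, which gives the stated bounds.
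\end{proof}

\appendix

\section{A Coupling Form of the Spread Lemma}\label{apx:coupling}

We follow the resampling argument of~\cite{MNSZ}, keeping track of the law of the whole set and allowing unequal probabilities.

\begin{proof}[Proof of Lemma~\ref{lem:coupling}]
Let $W_1,\ldots,W_\ell$ be independent sets, each containing every $e$ independently with probability $12p_e$.
Write $\sigma(K)=12^{|K|}p(K)$, so that being spread means $\Pr[K\subseteq X]\le4^{-|K|}\sigma(K)$.
We construct $X_0=X,X_1,\ldots,X_\ell$, each with the law of $X$, such that
\[
J_i=X_i\setminus(W_1\cup\cdots\cup W_i)
\]
is spread conditioned on $W_1,\ldots,W_i$, and $\Ex|J_i|\le2^{-i}|E|$.

Given $X_i$, condition on $W_1,\ldots,W_i$.
Write $J=J_i$, and let $\lambda$ be its conditional law.
Draw $W_{i+1}$ independently of $X_i$, and put $Y=J\cup W_{i+1}$.
Let $X_{i+1}$ be a fresh sample from the conditional law of $X_i$ given $Y$.
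It has the same law as $X_i$.
The set $J'=X_{i+1}\setminus(W_1\cup\cdots\cup W_i)$ lies in $Y$, so $J_{i+1}\subseteq J\cap J'$.
Since $J$ is spread and independent of $W_{i+1}$, the set $J_{i+1}$ is spread conditioned on $W_{i+1}$.
It remains to show that $\Ex|J\cap J'|\le\Ex|J|/2$.

Define $\Lambda(y)=\sum_{a\subseteq y}\lambda(a)/\sigma(a)$.
For $a\subseteq y$, we have $\Pr[Y=y\mid J=a]=\Pr[W_{i+1}=y]/\sigma(a)$.
Hence $\Pr[Y=y]=\Lambda(y)\Pr[W_{i+1}=y]$.
This gives $\Ex[1/\Lambda(Y)]\le1$, and so $\Ex\log_2\Lambda(Y)\ge0$ by Jensen's inequality.

Given $J$ and $Y$, the set $J'$ equals $a\subseteq Y$ with probability $\lambda(a)/(\sigma(a)\Lambda(Y))$.
Since $\Pr[a\subseteq Y\mid J]=\sigma(a\setminus J)$,
\[
\Ex\bigl[\Lambda(Y)\,4^{|J\cap J'|}\bigm|J\bigr]
=\sum_a\lambda(a)\frac{4^{|J\cap a|}}{\sigma(J\cap a)}
\le\sum_{K\subseteq J}\frac{4^{|K|}}{\sigma(K)}\sum_{a\supseteq K}\lambda(a)
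\le2^{|J|}.
\]
Taking logarithms and applying Jensen's inequality gives $\Ex\log_2\Lambda(Y)+2\Ex|J\cap J'|\le\Ex|J|$, which completes the induction.

Thus $X_\ell\subseteq W_1\cup\cdots\cup W_\ell$ except with probability at most $\Ex|J_\ell|\le2^{-\ell}|E|$.
This union contains each $e$ independently with probability at most $12\ell p_e$, so adding elements independently turns it into a random cover.
\end{proof}

\end{document}
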